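\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\gpq}{G_{p,q}(\C)}
\newcommand{\dd}{i\,\partial\overline{\partial}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\MM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The sharp form of Tian's inequality]{The sharp form of Tian's inequality on Grassmann and flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

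\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\footnotesize
\textsc{Abstract. ---} We find the best constant and all the extremal functions in Tian's inequality, for every invariant K\"ahler metric on a flag manifold. When the metric is Einstein, as on the Grassmann manifold, we show that a single explicit function has the largest sublevel sets at every level. We also obtain the Wehrl-type inequality of Lieb and Solovej for all convex functions on these manifolds. The proofs combine Berndtsson's convexity theorem with a wave equation given by the Casimir operator.

\medskip
\textsc{R\'esum\'e. ---} Nous d\'eterminons la meilleure constante et les fonctions extr\'emales de l'in\'egalit\'e de Tian pour toute m\'etrique k\"ahl\'erienne invariante sur une vari\'et\'e de drapeaux. Pour les m\'etriques d'Einstein, nous obtenons la majoration optimale du volume des ensembles de sous-niveau, ainsi que l'in\'egalit\'e de Lieb et Solovej pour toutes les fonctions convexes.
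\end{minipage}
\end{center}

\section{Introduction}

Let $M$ be a compact complex manifold, $\omega$ a K\"ahler form on $M$, and $\nu$ its volume measure, normalized to have mass $1$. We call \emph{admissible} any quasi-plurisubharmonic function $\varphi\not\equiv-\infty$ such that $\omega+\dd\varphi\geq0$. We do not require $\varphi$ to be smooth. \emph{Tian's invariant} $\alpha(\omega)$ is the supremum of the numbers $\alpha$ for which \emph{Tian's inequality}
\begin{equation}\label{tian}
\int_M e^{-\alpha(\varphi-\sup\varphi)}\,d\nu\leq C(\alpha)
\end{equation}
holds with a constant independent of the admissible function $\varphi$. When $\omega/2\pi$ represents the first Chern class, it is written $\alpha(M)$. It was introduced in \cite{Ti} as a tool for constructing K\"ahler--Einstein metrics.

Let $\gpq$ be the Grassmann manifold of $p$-planes in $\C^{p+q}$. We represent a plane by a $(p+q)\times p$ matrix $S$ of rank $p$, with upper $p\times p$ block $S_0$, and we put
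\[
\omega=\dd\log\det(S^*S),\qquad \psi=\log\frac{|\det S_0|^2}{\det(S^*S)}.
\]
The Ricci form is $(p+q)\,\omega$. Grivaux \cite{Gr} proved that $\alpha(\omega)=1$, that is, $\alpha(\gpq)=1/(p+q)$. The algebraic counterpart of this result is due to Hwang \cite{Hw}. On other flag manifolds, the invariant can be obtained from the work of Pasquier \cite{Pa} and Smirnov \cite{Sm} on singularities of divisors, combined with Demailly's appendix to \cite{CS}.

These results determine the range of $\alpha$ in \eqref{tian}. They do not give the constant $C(\alpha)$, the extremal functions, or the behaviour at the critical exponent. On the Grassmann manifold we settle these three questions as follows.

\begin{theorem}\label{thA}
Let $\varphi$ be admissible on $\gpq$, with $\sup\varphi=0$. For every $t>0$,
\begin{equation}\label{grtail}
\nu\{\varphi<-t\}\leq\nu\{\psi<-t\}\leq\frac{(p+q-1)!}{(p-1)!\,(q-1)!}\;e^{-t},
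\end{equation}
and the last constant is optimal. For $0<\alpha<1$,
\begin{equation}\label{grconst}
\int_{\gpq}e^{-\alpha\varphi}\,d\nu\leq\prod_{i=1}^p\prod_{j=1}^q\frac{i+j-1}{i+j-1-\alpha},
\end{equation}
with equality if and only if $\varphi$ is the composite of $\psi$ with a unitary transformation.
\end{theorem}

The natural setting for this theorem is a flag manifold $M=G/P$, where $G$ is a complex semisimple group with maximal compact subgroup $K$. The $K$-invariant K\"ahler forms on $M$ are indexed by real dominant weights $\lambda=\sum\lambda_i\varpi_i$. Each of them comes with an explicit admissible function $\psi$, whose maximum is $0$ (Section~\ref{secflag}). We call \emph{models} the functions $\psi\circ k+\mathrm{const}$, with $k\in K$. Let $\rho$ be half the sum of the positive roots, let $R_\lambda$ be the set of positive roots not orthogonal to $\lambda$, and put
\[
\Lambda=\max_i\lambda_i,\qquad k_\beta=\frac{\sca\rho\beta}{\sca\lambda\beta}\quad(\beta\in R_\lambda).
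\]
Finally, define the means
\[
\MM_a(\varphi)=\frac1a\log\int_Me^{a\varphi}d\nu\quad(a\in\R,\ a\neq0),\qquad
\MM_0(\varphi)=\int_M\varphi\,d\nu,\qquad \MM_\infty(\varphi)=\sup\varphi .
\]

\begin{theorem}\label{thB}
Let $\omega$ be any invariant K\"ahler form on a flag manifold, and let $\varphi$ be admissible. The function
\[
a\longmapsto d_a(\varphi)=\MM_a(\varphi)-\MM_a(\psi),\qquad -1/\Lambda<a\leq\infty,
\]
is finite. It is constant if $\varphi$ is a model, and strictly decreasing otherwise. In particular, for $0<\alpha<1/\Lambda=\alpha(\omega)$,
\[
\int_Me^{-\alpha(\varphi-\sup\varphi)}d\nu\leq\prod_{\beta\in R_\lambda}\frac{k_\beta}{k_\beta-\alpha},\qquad
\int_Me^{-\alpha(\varphi-\int\varphi\,d\nu)}d\nu\leq\prod_{\beta\in R_\lambda}\frac{k_\beta\,e^{-\alpha/k_\beta}}{k_\beta-\alpha},
\]
and in each inequality the models are the only cases of equality.
\end{theorem}

For the metrics of Tian's original definition, we can compare distribution functions, and not only moments. Write $e_a(s)=e^{as}$ if $a\neq0$, and $e_0(s)=s$.

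\begin{theorem}\label{thC}
Suppose that the invariant K\"ahler form $\omega$ is Einstein, or more generally that it is Einstein on the factor of $M$ defined by each simple factor of $G$. Let $\varphi$ be admissible.
\begin{enumerate}
\item[1.] For every $t>0$, we have $\nu\{\varphi<\sup\varphi-t\}\leq\nu\{\psi<-t\}$.
\item[2.] Let $-1/\Lambda<a<\infty$, and normalize $\varphi$ by $\MM_a(\varphi)=\MM_a(\psi)$. Let $\Phi$ be convex on an open interval which contains $e_a(\varphi)$ and $e_a(\psi)$ almost everywhere. Then
\[
\int_M\Phi\bigl(e_a(\varphi)\bigr)d\nu\leq\int_M\Phi\bigl(e_a(\psi)\bigr)d\nu .
\]
If $\Phi$ is strictly convex and the right side is finite, equality holds only for models.
\end{enumerate}
\end{theorem}

The hypothesis holds for the invariant metric in the anticanonical class of every flag manifold. It holds for all invariant K\"ahler metrics if $b_2(M)=1$, or if $M$ is Hermitian symmetric. We have not been able to remove it (see Remark~\ref{remopen}).

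The case $a=1$ bears on a problem about coherent states. Let $\lambda$ be integral, and let $v_\lambda$ be a unit highest weight vector of the irreducible representation $V_\lambda$. The \emph{Husimi function} of a density matrix $\sigma$ on $V_\lambda$ is $Q_\sigma(k)=(\sigma kv_\lambda\,|\,kv_\lambda)$, for $k\in K$.

\begin{corollary}\label{corD}
Suppose that the integral weight $\lambda$ satisfies the hypothesis of Theorem~\ref{thC}; for instance, $\lambda$ is a multiple of a fundamental weight, or of $\rho$. For every convex function $\Phi$ on $[0,1]$, the integral $\int_K\Phi(Q_\sigma)\,dk$ is maximal when $\sigma$ is the projection onto a line $\C\,kv_\lambda$. If $\Phi$ is strictly convex, there is no other maximizer.
\end{corollary}

Lieb and Solovej proved this inequality for $SU(2)$ \cite{LS1} and for the symmetric representations of $SU(N)$ \cite{LS2}, that is, on projective spaces. On $\PP^1(\C)$ there are also isoperimetric proofs \cite{Fr,KNOT}. The problem for other representations is recorded as open in \cite{GO}. For arbitrary compact semisimple groups, Sugita \cite{Su} treated integer powers, and Zhang \cite{Zh} recently treated all positive powers and $x\log x$. To our knowledge, general convex functions had not been treated on $\gpq$ for $p,q\geq2$.

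Zhang's paper is the closest to ours in method. For positive exponents, Theorem~\ref{thB} is essentially his theorem, stated for admissible functions. Summing the second variations at a maximizer by means of the Casimir operator is his idea, which he relates to \cite{FL}. The negative exponents, which are the ones in \eqref{tian}, require Berndtsson's convexity theorem \cite{Be1,Be2}. We use that theorem in the manner of Berndtsson and Lempert \cite{BL}, through the fact that a convex function bounded above on a half-line is monotone. The main new step is Proposition~\ref{key}, which controls the volume of each individual level set under the action of $G$. It can be seen as a complex analogue of the inequality of Fefferman, Jodeit and Perlman \cite{FJP} for the spherical measure of convex sets.

Section~\ref{secflag} fixes the notation and computes the distribution of $\psi$. Section~\ref{secgen} studies how the integrals of an admissible function vary under $G$. The theorems are proved in Section~\ref{secproofs}.

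\section{Basic properties of flag manifolds}\label{secflag}

We refer to \cite{Kn} and \cite[Chapter 8]{Bes} for the standard facts recalled here. Let $G$ be a connected and simply connected complex semisimple group, with maximal compact subgroup $K$. Write $\fg=\fk\oplus\fp$ with $\fp=i\fk$. Let $Z\mapsto Z^*$ be the antilinear involution of $\fg$ which fixes $\fp$. The Killing form $\sca\cdot\cdot$ is complex bilinear, and Euclidean on $\fp$.

Fix a maximal torus $T$ of $K$ and a system of positive roots, and identify $\fa=i\,\mathrm{Lie}(T)$ with its dual. The simple roots are denoted by $\beta_i$ and the fundamental weights by $\varpi_i$. For $X\in\fp$, we write $X^+$ for the dominant element of $\fa$ which is conjugate to $X$ under $K$. The $i$-th fundamental representation carries a $K$-invariant Hermitian product $(\cdot\,|\,\cdot)$ and a unit highest weight vector $v_i$.

Let $\lambda=\sum\lambda_i\varpi_i\neq0$, with real $\lambda_i\geq0$. Let $P$ be the common stabilizer of the lines $\C v_i$ with $\lambda_i>0$. Let $\pi:G\to M=G/P$ be the projection, and put $o=\pi(1)$. The formulas
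\[
N_\lambda(g)=\sum_i\lambda_i\log\|gv_i\|^2,\qquad \pi^*\omega_\lambda=\dd N_\lambda
\]
define a $K$-invariant K\"ahler form $\omega=\omega_\lambda$ on $M$, and all invariant K\"ahler forms arise in this way. The measure $\nu$ is the image of the Haar probability measure of $K$. The Ricci form is $\omega_\delta$, where
\[
\delta=\sum_{\beta\in R_\lambda}\beta=\sum_i\delta_i\varpi_i,\qquad \delta_i\geq2\ \text{ if }\lambda_i>0,\qquad\delta_i=0\ \text{ otherwise}.
\]
Thus $\omega$ is Einstein exactly when $\delta=\kappa\lambda$ for some $\kappa>0$. Since $2\rho-\delta$ is a sum of positive roots orthogonal to $\lambda$, we have
\begin{equation}\label{rhodelta}
c:=2\sca\rho\lambda=\sca\delta\lambda,\qquad 2\sca\rho{X^+}\geq\sca\delta{X^+}\quad(X\in\fp).
\end{equation}

A function $\varphi$ on $M$ is admissible if and only if $\hat\varphi=\varphi\circ\pi+N_\lambda$ is plurisubharmonic on $G$. For $g\in G$, we define $\varphi_g$ by $\widehat{\varphi_g}(h)=\hat\varphi(gh)$. Explicitly,
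\[
\varphi_g(x)=\varphi(gx)+n(g,x),\qquad\text{where } n(g,ko)=N_\lambda(gk)\quad(k\in K).
\]
This operation preserves admissibility. We have $(\varphi_g)_h=\varphi_{gh}$, and $\varphi_k=\varphi\circ k$ for $k\in K$. The largest eigenvalue of $X\in\fp$ in the $i$-th fundamental representation is $\sca{\varpi_i}{X^+}$. Therefore
\begin{equation}\label{supbound}
\sup\varphi_{\exp(tX/2)}\leq\sup\varphi+t\sca\lambda{X^+}\qquad(t\geq0).
\end{equation}

The function $\psi$ of the introduction is defined by
\[
\hat\psi(g)=\sum_i\lambda_i\log|(gv_i\,|\,v_i)|^2 .
\]
It is admissible and $T$-invariant, and $\psi\leq\psi(o)=0$. It is finite exactly on the open cell
\[
\mathcal U=\exp\Bigl(\bigoplus_{\beta\in R_\lambda}\fg_{-\beta}\Bigr)\,o,
\]
which has full measure. On $\mathcal U$ we have $\omega+\dd\psi=0$.

The next lemma is a form of the classical product formula of Gindikin and Karpelevich.

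\begin{lemma}\label{law}
Let $(\xi_\beta)$ be independent exponential random variables of mean $1$. Under $\nu$, the function $-\psi$ has the law of $\sum_{\beta\in R_\lambda}\xi_\beta/k_\beta$. In particular,
\[
\int_Me^{a\psi}d\nu=\prod_{\beta\in R_\lambda}\frac{k_\beta}{k_\beta+a}\quad\text{for }a>-1/\Lambda,
\]
and this integral is infinite for $a\leq-1/\Lambda$.
\end{lemma}

\begin{proof}
Let $\mu=\sum n_i\varpi_i$ be dominant and integral. The vector $\bigotimes v_i^{\otimes n_i}$ generates $V_\mu$. Schur orthogonality and Weyl's dimension formula give
\[
\int_K\prod_i|(kv_i|v_i)|^{2n_i}dk=\frac1{\dim V_\mu}=\prod_{\beta>0}\frac{\sca\rho\beta}{\sca{\rho+\mu}\beta}
=\mathbb E\exp\Bigl(-\sum_{\beta>0}\frac{\sca\mu\beta}{\sca\rho\beta}\,\xi_\beta\Bigr).
\]
A probability measure on a cube is determined by its moments. Hence the vectors with coordinates $-\log|(kv_i|v_i)|^2$ and $\sum_{\beta>0}\xi_\beta\sca{\varpi_i}\beta/\sca\rho\beta$ have the same law. This proves the first assertion. Since $\Lambda\rho-\lambda$ is dominant and orthogonal to some simple root, we have $\min k_\beta=1/\Lambda$, and the rest follows.
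\end{proof}

\begin{lemma}\label{limit}
Put $g_t=\exp(t\lambda/2)$, and let $\varphi$ be continuous on $M$. Then
\[
\min\varphi+\psi\leq\varphi_{g_t}-t|\lambda|^2\leq\max\varphi\qquad(t\geq0),
\]
and $\varphi_{g_t}-t|\lambda|^2$ converges to $\varphi(o)+\psi$ on $\mathcal U$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_i>0$. Every weight of the $i$-th fundamental representation other than $\varpi_i$ is obtained from $\varpi_i-\beta_i$ by subtracting positive roots. Its product with $\lambda$ is therefore less than $\sca{\varpi_i}\lambda$. So, for $k\in K$, the number $e^{-t\sca{\varpi_i}\lambda}\|g_tkv_i\|^2$ decreases from $1$ to $|(kv_i|v_i)|^2$. It follows that $n(g_t,\cdot)-t|\lambda|^2$ decreases from $0$ to $\psi$. Moreover $g_tx\to o$ for $x\in\mathcal U$, because $\Ad(g_t)$ contracts $\fg_{-\beta}$ for $\beta\in R_\lambda$.
\end{proof}

We shall use two general properties of admissible functions. First, each of them is the limit of a decreasing sequence of smooth admissible functions (Demailly; see \cite{BK}), and the suprema then converge too. Second, the set
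\[
\mathcal K=\{\varphi\text{ admissible}:\ \sup\varphi=0\}
\]
is compact in $L^1(\nu)$ (see \cite{GZ}).

\section{Some general results on integrals of admissible functions}\label{secgen}

In this section $\varphi$ is smooth and admissible. For a function $\Psi$ of one real variable, we put
\[
U_\Psi(g,s)=\int_M\Psi(\varphi_g+s)\,d\nu=\int_K\Psi\bigl(\hat\varphi(gk)+s\bigr)dk,\qquad (g,s)\in G\times\R .
\]
We also put $u_a(g)=\MM_a(\varphi_g)$. A real function $F$ on $G\times\R$ is called \emph{invariant} if $F(gk,s)=F(g,s)$ for all $k\in K$; this is the case for $U_\Psi$ and $u_a$. We say that $F$ is \emph{plurisubharmonic} if $(g,z)\mapsto F(g,z+\bar z)$ is plurisubharmonic on $G\times\C$. A subscript $s$ denotes a derivative in $s$.

\subsection{A wave equation}

For $Z\in\fg$, let $\partial_ZF$ and $\overline\partial_ZF$ be the derivatives of $F(g e^{\tau Z},s)$ with respect to $\tau$ and $\bar\tau$ at $\tau=0$. The map $Z\mapsto\partial_Z$ is a complex linear homomorphism of Lie algebras. If $F$ is invariant, then
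\begin{equation}\label{bar}
\overline\partial_ZF=\partial_{Z^*}F .
\end{equation}
Indeed, this holds for $Z\in\fk$, and both sides are antilinear in $Z$. For invariant $F$ and $X\in\fp$, the functions $\partial_XF$ and $\partial_X^2F$ are the first two derivatives of $t\mapsto F(ge^{tX/2},s)$ at $0$. We define $\nabla F\in\fp$ by $\sca{\nabla F}Z=\partial_ZF$.

Let $(X_j)$ be an orthonormal basis of $\fp$. For $v\in\fp$, put
\[
\Delta=\sum_j\partial_{X_j}^2,\qquad D_Z=\partial_Z-\sca vZ\partial_s,\qquad
L_v=\sum_jD_{X_j}^2=\Delta-2\,\partial_v\partial_s+|v|^2\partial_s^2 .
\]
These second order operators do not depend on the basis, and the Casimir operator $\Delta=L_0$ commutes with right translations.

Choose an orthonormal basis $(H_j)$ of $\fa$, and root vectors with $E_{-\beta}=E_\beta^*$ and $\sca{E_\beta}{E_{-\beta}}=1$, so that $[E_\beta,E_{-\beta}]=\beta$. Since $[D_Z,D_{Z'}]=\partial_{[Z,Z']}$, we have
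\begin{equation}\label{casimir}
L_v=\sum_jD_{H_j}^2+2\sum_{\beta>0}D_{E_{-\beta}}D_{E_\beta}+\partial_{2\rho}.
\end{equation}

\begin{lemma}\label{wave}
If $\Psi$ is smooth, then $U=U_\Psi$ satisfies
\begin{equation}\label{eqwave}
\Delta U=|\lambda|^2U_{ss}+c\,U_s .
\end{equation}
For every real $a$,
\begin{equation}\label{equa}
\Delta u_a=c+a\bigl(|\lambda|^2-|\nabla u_a|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $f(g,s)=\Psi(\hat\varphi(g)+s)$. For $\beta>0$ and $H\in\fa$, we have
\[
\hat\varphi(ge^{\tau E_\beta})=\hat\varphi(g),\qquad
\hat\varphi(ge^{\tau H})=\hat\varphi(g)+(\tau+\bar\tau)\sca\lambda H .
\]
So $\partial_{E_\beta}f=0$ and $\partial_Hf=\sca\lambda H f_s$. By \eqref{casimir} with $v=0$, the function $f$ satisfies \eqref{eqwave}. Averaging its right translates over $K$ gives \eqref{eqwave} for $U$. Taking $\Psi=e_a$ gives \eqref{equa}.
\end{proof}

\subsection{Plurisubharmonicity}

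We need the following theorem of Berndtsson. It is \cite[Theorem 1.2]{Be1} applied to the anticanonical bundle; see also \cite{Be2}. \emph{Let $D$ be a complex manifold and $f$ a smooth real function on $D\times M$. Suppose that $\omega_\delta+\dd f\geq0$ on $D\times M$, where the Ricci form $\omega_\delta$ of $\nu$ is pulled back from $M$. Then $z\mapsto-\log\int_Me^{-f(z,\cdot)}d\nu$ is plurisubharmonic on $D$.}

\begin{lemma}\label{psh}
The following functions $F$ are plurisubharmonic:
\begin{enumerate}
\item[1.] $F(g,s)=-\log\int_Me^{-\kappa\theta(\varphi_g+s)}d\nu$, where $\kappa>0$, the weight $\delta-\kappa\lambda$ is dominant, and $\theta$ is smooth and convex with $0\leq\theta'\leq1$;
\item[2.] $F(g,s)=u_a(g)+s$, where $-1/\Lambda<a<\infty$.
\end{enumerate}
In both cases, for every $X\in\fp$, the function $t\mapsto F\bigl(e^{tX/2},s-t\sca\lambda{X^+}\bigr)$ is convex and nonincreasing on $[0,\infty)$. Consequently, at $g=1$,
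\begin{equation}\label{slope}
\sca{\nabla F}X\leq\sca\lambda{X^+}\,F_s .
\end{equation}
\end{lemma}

\begin{proof}
The function $(g,z,h)\mapsto\hat\varphi(gh)+z+\bar z$ is plurisubharmonic. Hence $f(g,z,x)=\varphi_g(x)+z+\bar z$ satisfies $\omega_\lambda+\dd f\geq0$ on $G\times\C\times M$. It follows that
\[
\omega_\delta+\dd\bigl(\kappa\theta(f)\bigr)\geq\omega_\delta-\kappa\theta'(f)\,\omega_\lambda\geq\omega_{\delta-\kappa\lambda}\geq0,
\]
and Berndtsson's theorem gives the first case.

The second case with $a<0$ follows from the first, with $\theta(s)=s$ and $\kappa=-a$. For $a\geq0$, it holds because integrals preserve plurisubharmonicity and logarithmic plurisubharmonicity.

The function $\tau\mapsto F\bigl(e^{\tau X},s-(\tau+\bar\tau)\sca\lambda{X^+}\bigr)$ is subharmonic, and it depends only on $t=\tau+\bar\tau$. So it is convex in $t$. We have $F\leq\kappa\theta(\sup\varphi_g+s)$ in the first case, and $F\leq\sup\varphi_g+s$ in the second. By \eqref{supbound}, our convex function is bounded above for $t\geq0$, and so it is nonincreasing. Its derivative at $0$ gives \eqref{slope}.
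\end{proof}

For an invariant function, plurisubharmonicity says more than convexity along the curves $e^{tX/2}$. The following lemma records the gain.

\begin{lemma}\label{levi}
If $F$ is smooth, invariant and plurisubharmonic, then $L_vF\geq2\sca\rho{(\nabla F)^+}$ for every $v\in\fp$.
\end{lemma}

\begin{proof}
For $Z\in\fg$, the function $\tau\mapsto F\bigl(ge^{\tau Z},s-2\operatorname{Re}(\tau\sca vZ)\bigr)$ is subharmonic. By \eqref{bar}, its derivative $\partial_\tau\partial_{\bar\tau}$ at $0$ is $D_ZD_{Z^*}F$, which is therefore nonnegative. Taking $Z=H_j$ and $Z=E_{-\beta}$ in \eqref{casimir}, we get $L_vF\geq2\sca\rho{\nabla F}$.

Now replace the vectors $H_j$ and $E_{\pm\beta}$ by their images under $\Ad(k)$, for $k\in K$. This does not change $L_v$, and it replaces $\rho$ by $\Ad(k)\rho$. At a given point, it remains to choose $k$ such that $\Ad(k^{-1})\nabla F$ is dominant.
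\end{proof}

\subsection{Variation of the level sets for an Einstein metric}

Inequality \eqref{slope} concerns particular integrals of $\varphi$. For an Einstein metric, a similar bound holds for the integral of every monotone function of $\varphi$.

\begin{proposition}\label{key}
Assume the hypothesis of Theorem~\ref{thC}. For every smooth nondecreasing function $\chi$, we have
\begin{equation}\label{causal}
|\nabla U_\chi|\leq|\lambda|\,\partial_sU_\chi\qquad\text{on }G\times\R .
\end{equation}
\end{proposition}

\begin{proof}
Replacing $\varphi$ by $\varphi_g$, we may work at $g=1$. In the first two steps we assume that $\delta=\kappa\lambda$. By \eqref{rhodelta}, we then have $c=\kappa|\lambda|^2$.

\medskip
(1) Let $\varepsilon>0$ and $\theta(s)=\varepsilon\log(1+e^{s/\varepsilon})$. This function is positive and convex, and $0<\theta'<1$. We first prove \eqref{causal} for
\[
\chi_\varepsilon=(\theta'-1)e^{-\kappa\theta},\qquad\text{which satisfies}\qquad
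\chi_\varepsilon'=\bigl(\theta''+\kappa\theta'(1-\theta')\bigr)e^{-\kappa\theta}>0 .
\]
Put
\[
W=U_{e^{-\kappa\theta}},\qquad A=U_{\theta'e^{-\kappa\theta}},\qquad B=A-W=U_{\chi_\varepsilon},\qquad F=-\log W .
\]
Then $0<A<W$ and $W_s=-\kappa A$. At the point under consideration, define $m\in\fp$ by $\nabla W=W_s\,m$, so that
\[
\nabla F=F_s\,m,\qquad F_s=\kappa A/W>0 .
\]
By Lemma~\ref{psh}, the function $F$ is plurisubharmonic, and \eqref{slope} with $X=m$ gives $|m|^2\leq\sca\lambda{m^+}$. So Lemma~\ref{levi} and \eqref{rhodelta} yield, for every $v\in\fp$,
\begin{equation}\label{lower}
L_vF\geq\frac{\kappa A}W\,\sca\delta{m^+}=\frac{\kappa^2A}W\,\sca\lambda{m^+}\geq\frac{\kappa^2A}W\,|m|^2 .
\end{equation}

We now compute $L_vF$ by means of the wave equation. For any function $U$, write
\[
\mathcal Q_v(U)=(|\lambda|^2+|v|^2)\,U_s-2\,\partial_vU .
\]
By \eqref{eqwave},
\[
L_vW=\mathcal Q_v(W_s)+c\,W_s=-\kappa\bigl(\mathcal Q_v(B)+\mathcal Q_v(W)+\kappa|\lambda|^2A\bigr).
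\]
Since $\mathcal Q_v(W)=-\kappa A\bigl(|\lambda|^2+|v-m|^2-|m|^2\bigr)$, this becomes
\[
L_vW=-\kappa\bigl(\mathcal Q_v(B)+\kappa A|m|^2-\kappa A|v-m|^2\bigr).
\]
Therefore
\begin{align*}
L_vF&=-\frac{L_vW}W+\frac{|\nabla W-W_s\,v|^2}{W^2}\\
&=\frac\kappa W\,\mathcal Q_v(B)+\frac{\kappa^2A}W\,|m|^2-\frac{\kappa^2A}W\Bigl(1-\frac AW\Bigr)|v-m|^2 .
\end{align*}
Comparing with \eqref{lower} and using $A<W$, we find that $\mathcal Q_v(B)\geq0$ for every $v$. As $B_s>0$, we can take $v=\nabla B/B_s$. This gives $|\nabla B|^2\leq|\lambda|^2B_s^2$, which is \eqref{causal} for $\chi_\varepsilon$.

\medskip
(2) At a given point, \eqref{causal} depends only on the restriction of $\chi'$ to a compact interval. So we may assume that $\chi'$ has compact support. The set of functions $\chi'$ for which \eqref{causal} holds at every point is a convex cone. It is invariant under translations and closed under uniform limits. By (1), it contains the convolutions $\chi'*\chi_\varepsilon'$.

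The function $\chi_\varepsilon$ increases from $-1$ to $0$. As $\varepsilon\to0$, it tends to $-1$ on $(-\infty,0)$ and to $0$ on $(0,\infty)$. Thus $\chi_\varepsilon'$ is an approximate identity, and $\chi'*\chi_\varepsilon'\to\chi'$ uniformly. This proves the proposition when $\omega$ is Einstein.

\medskip
(3) In general, write $\lambda=\sum\lambda^{(j)}$ and $\nabla=\sum\nabla^{(j)}$ according to the simple factors of $G$. These decompositions are orthogonal. Apply the Einstein case on the $j$-th factor of $M$, with the other variables fixed, and then integrate in those variables. We obtain $|\nabla^{(j)}U_\chi|\leq|\lambda^{(j)}|\,\partial_sU_\chi$; this is trivial if $\lambda^{(j)}=0$. Summing the squares gives \eqref{causal}.
\end{proof}

\section{Tian's inequality on flag manifolds}\label{secproofs}

From now on, admissible functions may be singular. We keep the notation $U_\Psi$ and $u_a$, and we recall that $d_a(\varphi)=\MM_a(\varphi)-\MM_a(\psi)$. The metric is arbitrary in Sections~\ref{subsup} and~\ref{submon}.

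\subsection{The best constant}\label{subsup}

\begin{proposition}\label{sup}
If $\varphi$ is admissible and $-1/\Lambda<a<\infty$, then $d_a(\varphi)\geq\sup\varphi$.
\end{proposition}

\begin{proof}
By decreasing approximation, we may assume that $\varphi$ is smooth. Composing with an element of $K$, we may assume that $\varphi(o)=\sup\varphi$. By Lemma~\ref{psh}, the function $t\mapsto\MM_a(\varphi_{g_t}-t|\lambda|^2)$ is nonincreasing. By Lemma~\ref{limit} and dominated convergence, which Lemma~\ref{law} justifies, it tends to $\varphi(o)+\MM_a(\psi)$.
\end{proof}

With $a=-\alpha$, this is \eqref{tian} with the constant $\int e^{-\alpha\psi}d\nu$. In view of Lemma~\ref{law}, we recover $\alpha(\omega)=1/\Lambda$. Two further consequences will be needed.

\medskip\noindent
\emph{Continuity.} For $-1/\Lambda<a<\infty$, the map $\varphi\mapsto e_a(\varphi)$ is continuous from $\mathcal K$ to $L^1(\nu)$, and so $d_a$ is continuous on $\mathcal K$. This is clear for $a\geq0$. For $a<0$, the functions $e^{a\varphi}$ are uniformly integrable, by Proposition~\ref{sup} applied with a slightly smaller exponent.

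\medskip\noindent
\emph{Regularity.} Call a smooth function $\Psi$ \emph{moderate} if, for some $\alpha\in(0,1/\Lambda)$, the function $\Psi$ and each of its derivatives are $O(e^{-\alpha s})$ as $s\to-\infty$. The change of variables $y=gx$ gives
\[
U_\Psi(g,s)=\int_M\Psi\bigl(\varphi(y)+n(g,g^{-1}y)+s\bigr)J(g,y)\,d\nu(y),
\]
where $n$ and the Jacobian $J$ are smooth. Derivatives in $(g,s)$ do not fall on $\varphi$, and $e^{-\alpha\varphi}$ is integrable. So $U_\Psi$ is smooth when $\Psi$ is moderate. If smooth admissible functions decrease to $\varphi$, then by dominated convergence the corresponding integrals converge to $U_\Psi$ with all their derivatives.

Hence Lemma~\ref{wave} and Proposition~\ref{key} hold for every admissible $\varphi$, provided that $\Psi$ and $\chi$ are moderate and $a>-1/\Lambda$. The convexity and monotonicity statement of Lemma~\ref{psh} for $u_a$ passes to the limit as well.

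\subsection{Monotonicity of the means}\label{submon}

Two lemmas will serve to identify the maximizers.

\begin{lemma}\label{grad}
Let $\varphi$ be admissible and $-1/\Lambda<a<\infty$. If $|\nabla u_a(1)|\geq|\lambda|$, then $d_a(\varphi)=\sup\varphi$.
\end{lemma}

\begin{proof}
Put $v=\nabla u_a(1)$. By \eqref{slope}, we have $|v|^2\leq\sca\lambda{v^+}\leq|\lambda|\,|v|$. The hypothesis thus forces $v^+=\lambda$. After composing $\varphi$ with an element of $K$, we have $v=\lambda$.

The function $t\mapsto u_a(g_t)-t|\lambda|^2$ is convex and nonincreasing on $[0,\infty)$, and its derivative at $0$ vanishes. It is therefore constant. Hence, for all $t\geq0$,
\[
\MM_a(\varphi)=\MM_a\bigl(\varphi_{g_t}-t|\lambda|^2\bigr)\leq\sup\varphi+\MM_a\bigl(n(g_t,\cdot)-t|\lambda|^2\bigr).
\]
By Lemma~\ref{limit} for the zero function, the last term tends to $\MM_a(\psi)$. So $d_a(\varphi)\leq\sup\varphi$, and Proposition~\ref{sup} gives equality.
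\end{proof}

\begin{lemma}\label{rigid}
If $\varphi$ is admissible and $d_b(\varphi)=\sup\varphi$ for some $b\in(0,\infty)$, then $\varphi$ is a model.
\end{lemma}

\begin{proof}
We may assume that $\varphi(o)=\sup\varphi=0$. The function $f=\varphi-\psi$ is plurisubharmonic on $\mathcal U$, and $f(o)=0$. With $d\mu=e^{b\psi}d\nu$, the hypothesis reads $\int e^{bf}d\mu=\int d\mu$.

Let $n_\beta$ be the value of the root $\beta$ on the sum of the positive coroots; it is a positive integer if $\beta>0$. For $\zeta\in\C$ and $Y_\beta\in\fg_{-\beta}$, put
\[
\zeta\cdot\exp\Bigl(\sum_{\beta\in R_\lambda}Y_\beta\Bigr)o=\exp\Bigl(\sum_{\beta\in R_\lambda}\zeta^{n_\beta}Y_\beta\Bigr)o .
\]
For $|\zeta|=1$, this is the action of an element of $T$, so it preserves $\mu$.

For each $x\in\mathcal U$, the function $\zeta\mapsto f(\zeta\cdot x)$ is subharmonic on $\C$ and vanishes at $0$. Its mean on the unit circle is thus nonnegative. By Jensen's inequality, the mean of $e^{bf(\zeta\cdot x)}$ on the circle is at least $1$, and it equals $1$ only if $f(\zeta\cdot x)=0$ for almost every $\zeta$ on the circle. Integrating in $x$, we find that $f=0$ almost everywhere. Two admissible functions which agree almost everywhere are equal, so $\varphi=\psi$.
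\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
Let $-1/\Lambda<a<b<\infty$. The functional $d_b-d_a$ is unchanged by the addition of constants, and it is continuous on $\mathcal K$. So it attains its maximum over all admissible functions.

Let $\varphi$ be any maximizer. The function $u_b-u_a$ on $G$ is maximal at $g=1$. At that point, $\nabla u_a$ and $\nabla u_b$ have a common value $v$, and \eqref{equa} gives
\[
0\geq\Delta(u_b-u_a)=(b-a)\bigl(|\lambda|^2-|v|^2\bigr).
\]
By Lemma~\ref{grad}, we get $d_a(\varphi)=d_b(\varphi)=\sup\varphi$. The maximum is therefore $0$. Together with Proposition~\ref{sup}, this shows that $a\mapsto d_a(\varphi)$ is nonincreasing on $(-1/\Lambda,\infty]$ for every admissible $\varphi$.

Suppose that it is not strictly decreasing for some $\varphi$. Then $d_a(\varphi)=d_b(\varphi)$ for two finite exponents $a<b$. So $\varphi$ is a maximizer of $d_b-d_a$, and $d_a(\varphi)=\sup\varphi=d_\infty(\varphi)$ by the above. By monotonicity, $d_{b'}(\varphi)=\sup\varphi$ for all $b'>a$. Lemma~\ref{rigid} shows that $\varphi$ is a model. Conversely, $d_a$ is clearly independent of $a$ for a model.

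The two inequalities of the theorem are $d_{-\alpha}\geq d_\infty$ and $d_{-\alpha}\geq d_0$. Their constants are given by Lemma~\ref{law}, which also gives $\MM_0(\psi)=-\sum1/k_\beta$.
\end{proof}

\subsection{Einstein metrics}

We now assume the hypothesis of Theorem~\ref{thC}.

\subsubsection{Volume of the sublevel sets}

Let $\chi$ be smooth, bounded and nondecreasing. Suppose first that $\varphi$ is smooth and admissible, with $\varphi(o)=\sup\varphi=0$. By Proposition~\ref{key},
\[
\frac d{dt}\,U_\chi\bigl(g_t,-t|\lambda|^2\bigr)=\sca{\nabla U_\chi}\lambda-|\lambda|^2\,\partial_sU_\chi\leq0 .
\]
Letting $t\to+\infty$ and using Lemma~\ref{limit}, we get
\[
\int_M\chi(\varphi)\,d\nu\geq\int_M\chi(\psi)\,d\nu .
\]
By $K$-invariance and approximation, this holds for every $\varphi\in\mathcal K$. Given $t>0$, let $\chi$ decrease to the indicator function of $[-t,\infty)$. We obtain the first part of Theorem~\ref{thC}.\qed

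\subsubsection{Convex functionals}

Fix $a\in(-1/\Lambda,\infty)$, $y\in\R$ and $\varepsilon>0$. Put
\[
\Phi_\varepsilon(x)=\sqrt{(x-y)^2+\varepsilon^2},\qquad\Psi=\Phi_\varepsilon\circ e_a,\qquad\chi=\Psi'-a\Psi .
\]
The function $\Psi$ and its derivatives are $O(1+|e_a|)$, so $\Psi$ and $\chi$ are moderate. Moreover,
\[
\chi'=(e_a')^2\;\Phi_\varepsilon''\circ e_a>0 .
\]
Consider the functional
\[
\mathcal J(\varphi)=\int_M\Psi\bigl(\varphi-d_a(\varphi)\bigr)d\nu .
\]
It is unchanged by the addition of constants. It is continuous on $\mathcal K$, because $\Phi_\varepsilon$ is Lipschitz. Let $\varphi$ be a maximizer, normalized by $d_a(\varphi)=0$. Put
\[
U=U_\Psi,\qquad V=U_\chi=U_s-aU,\qquad v=\nabla u_a(1).
\]
The function $j(g)=\mathcal J(\varphi_g)=U\bigl(g,u_a(1)-u_a(g)\bigr)$ is maximal at $g=1$. In what follows, all derivatives are taken at $(1,0)$.

The first order condition is $\nabla U=U_s\,v$. By \eqref{eqwave} and \eqref{equa}, the second order condition gives
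\begin{align*}
0\geq\Delta j&=\Delta U-2\,\partial_vU_s+|v|^2U_{ss}-U_s\,\Delta u_a\\
&=(|\lambda|^2+|v|^2)\,U_{ss}-2\,\partial_vU_s-a\,(|\lambda|^2-|v|^2)\,U_s .
\end{align*}
Now $U_{ss}=V_s+aU_s$, and $\partial_vU_s=\partial_vV+a|v|^2U_s$ by the first order condition. The terms in $U_s$ cancel, and Proposition~\ref{key} yields
\[
0\geq(|\lambda|^2+|v|^2)\,V_s-2\sca{\nabla V}v\geq\bigl(|\lambda|-|v|\bigr)^2\,V_s .
\]
Since $V_s>0$, we have $|v|=|\lambda|$. Lemma~\ref{grad} gives $d_a(\varphi)=d_\infty(\varphi)$, so $\varphi$ is a model by Theorem~\ref{thB}. Thus the maximum of $\mathcal J$ is $\mathcal J(\psi)$.

Now let $\varphi$ be any admissible function with $d_a(\varphi)=0$. Letting $\varepsilon\to0$ in $\mathcal J(\varphi)\leq\mathcal J(\psi)$, we obtain
\[
h(y):=\frac12\int_M\bigl(|e_a(\psi)-y|-|e_a(\varphi)-y|\bigr)d\nu\geq0\qquad(y\in\R).
\]
As $e_a(\varphi)$ and $e_a(\psi)$ have the same integral, $h(y)$ is also the difference of the integrals of $(x-y)_+$, and of $(y-x)_+$, at $x=e_a(\psi)$ and $x=e_a(\varphi)$.

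Let $\Phi$ be convex on the open interval $I$ of the statement, and let $y_0\in I$. Up to an affine function,
\[
\Phi(x)=\int_{y\geq y_0}(x-y)_+\,\Phi''(dy)+\int_{y<y_0}(y-x)_+\,\Phi''(dy),
\]
where $\Phi''$ is a positive measure on $I$. By Tonelli's theorem,
\[
\int_M\Phi\bigl(e_a(\psi)\bigr)d\nu=\int_M\Phi\bigl(e_a(\varphi)\bigr)d\nu+\int_Ih\;d\Phi''\qquad\text{in }(-\infty,+\infty].
\]
This proves the inequality.

Suppose that $\Phi$ is strictly convex and that the two sides of the inequality are equal and finite. The support of $\Phi''$ is $I$, so the continuous function $h$ vanishes on $I$. Differentiating twice, we see that $\varphi$ and $\psi$ have the same law. Then $d_b(\varphi)=0$ for all $b$, and $\varphi$ is a model by Theorem~\ref{thB}. This completes the proof of Theorem~\ref{thC}.\qed

\begin{proof}[Proof of Corollary~\ref{corD}]
We have $N_\lambda(g)=\log\|gv_\lambda\|^2$ and $e^{\psi(ko)}=|(kv_\lambda|v_\lambda)|^2$. The function $\varphi=\log Q_\sigma$ is defined on $M$, and it is admissible since $\hat\varphi(g)=\log\|\sigma^{1/2}gv_\lambda\|^2$. By Schur orthogonality, $\int e^\varphi d\nu=1/\dim V_\lambda=\int e^\psi d\nu$. The real analytic functions $e^\varphi$ and $e^\psi$ take their values in $[0,1]$ and have mean in $(0,1)$, so they lie in $(0,1)$ almost everywhere.

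We can thus apply the second part of Theorem~\ref{thC} with $a=1$. In the case of equality, $\varphi=\psi\circ k'$ for some $k'\in K$. Then $Q_\sigma$ takes the value $1$ at some $k\in K$, and this forces $\sigma$ to be the projection onto $\C\,kv_\lambda$.
\end{proof}

\begin{remark}\label{remopen}
The Einstein hypothesis enters only through step (1) of Proposition~\ref{key}. That step needs a number $\kappa$ such that $\delta-\kappa\lambda$ is dominant and $\kappa|\lambda|^2=\sca\delta\lambda$, and these two conditions force $\delta=\kappa\lambda$. We do not know whether \eqref{causal} holds for the other invariant metrics. If it does, the proofs above give Theorem~\ref{thC} for every K\"ahler class, and Corollary~\ref{corD} for every representation.
\end{remark}

\subsection{The case of $\gpq$}

We finally deduce Theorem~\ref{thA}. Take $G=SL_{p+q}(\C)$ and $\lambda=\varpi_p$, so that $V_\lambda=\bigwedge^p\C^{p+q}$. If $S$ is the matrix of the first $p$ columns of $g$, then
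\[
N_\lambda(g)=\log\det(S^*S),\qquad \hat\psi(g)=\log|\det S_0|^2 .
\]
So $\omega$ and $\psi$ are those of the introduction. We have $\Lambda=1$ and $\delta=(p+q)\lambda$. The elements of $R_\lambda$ are the roots $\epsilon_{p+1-i}-\epsilon_{p+j}$, for $1\leq i\leq p$ and $1\leq j\leq q$, and the corresponding number $k_\beta$ is $i+j-1$. Theorem~\ref{thB} now gives \eqref{grconst} and its cases of equality. Theorem~\ref{thC} gives the first inequality in \eqref{grtail}.

Exactly one of the numbers $k_\beta$ equals $1$. By Lemma~\ref{law}, the function $-\psi$ has the law of $\xi+Y$, where $\xi$ is exponential of mean $1$, the variable $Y$ is independent of $\xi$, and
\[
\mathbb E\,e^Y=\prod_{(i,j)\neq(1,1)}\frac{i+j-1}{i+j-2}=q\prod_{i=2}^p\frac{q+i-1}{i-1}=\frac{(p+q-1)!}{(p-1)!\,(q-1)!}.
\]
Hence $e^t\,\nu\{\psi<-t\}=\mathbb E\min(e^t,e^Y)$, which increases to $\mathbb E\,e^Y$ as $t\to+\infty$. This proves the second inequality in \eqref{grtail} and shows that its constant is optimal.\qed

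\end{document}
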